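\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1.25in,vmargin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SI}{\mathcal{SI}}
\newcommand{\BI}{\mathcal{BI}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Out}{Out}

\title{\vspace{-30pt}Higher finiteness properties of hyperelliptic Torelli groups}
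\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-25pt}

\begin{abstract}
The period mapping on Torelli space is branched along the locus of hyperelliptic curves, each component of which is a classifying space for the hyperelliptic Torelli group $\SI_g$. We prove that, for every $k$, the group $\SI_g$ is of type $\F_k$ once $g\geq (k+1)(7k+4)/2$. The same holds for the kernel of the Burau representation at $t=-1$ on sufficiently many strands. The main ingredient is a finiteness theorem for the Birman exact sequence of $\SI_g$, whose kernel is infinitely generated. To prove it, we extend part of the theory of $\Sigma$-invariants to groups that are not yet known to be of type $\F_k$.
\end{abstract}

\section{Introduction}

This paper concerns the \emph{hyperelliptic Torelli group} $\SI_g$, which consists of the mapping classes of a closed genus $g$ surface that commute with a fixed hyperelliptic involution and act trivially on homology. For $g\ge3$ it is the fundamental group of each component of the branch locus of the period mapping. It is also the model for the group $\mathcal{ST}(n)\leq\Out(F_n)$ that Bregman--Fullarton \cite{BF} attach to the period mapping on outer space.

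Brendle--Margalit--Putman \cite{BMP} found an infinite generating set for $\SI_g$, and Bregman--Fullarton did the same for $\mathcal{ST}(n)$. The question behind these results is how finite such groups are (see \cite{Hain,Mar} for this circle of problems). Recall that a group is of \emph{type $\F_k$} if it has a classifying space with finite $k$-skeleton. Thus $\F_1$ means finitely generated and $\F_2$ means finitely presented. Put
\[ g_k=\tfrac12(k+1)(7k+4). \]
Our main theorem says that every one of these properties holds in large genus.

\begin{maintheorem}\label{thmA}
For every $k\geq1$ and every $g\geq g_k$, the group $\SI_g$ is of type $\F_k$.
\end{maintheorem}

Some restriction on the genus is necessary. Mess \cite{Mess} showed that $\SI_2$ is free of infinite rank. Brendle--Childers--Margalit \cite{BCM} showed that $H_{g-1}(\SI_g;\Z)$ is infinitely generated for all $g\geq2$, so $\SI_g$ is never of type $\F_{g-1}$; see also Spiridonov \cite{Spi}. We do not expect our quadratic bound to be sharp.

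For the full Torelli group, Gaifullin \cite{Gai} recently proved that $H_k$ is finitely generated when $k\leq g-2$. He shows that transvections act unipotently on homology, using the complex of homologous curves, and then applies bounded generation of $\Sp_{2g}(\Z)$. We owe to his paper the idea of combining control of transvections with bounded generation. There are two obstacles to using it here. Disjoint symmetric nonseparating curves are homologous only if they are isotopic, so the complex of homologous curves is unavailable. Moreover, finitely generated homology does not imply type $\F_k$, and the obstruction to type $\F_k$ is not a module over the symplectic group. For the homotopical problem in $\mathrm{Aut}(F_n)$, Ershov \cite{Ers} has proved finite presentability of certain partial Torelli groups.

The proof of Theorem~\ref{thmA} is by induction on $k$. We first show that the point-pushing subgroup in the Birman exact sequence, although infinitely generated, contributes only finitely many cells through dimension $k$. Pushing along two curves that meet once, we deduce that the $k$-cells coming from a subsurface of genus $g-1$ are all consequences of finitely many cells in genus $g$. This replaces the complex of homologous curves. We finish by adapting an argument of Shalom \cite{Sha} from the study of property (T).

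The induction also covers stabilizers of systems of symmetric curves, and this has a consequence for braid groups. Let $\BI_n$ be the kernel of the unreduced Burau representation of $B_n$ evaluated at $t=-1$.

\begin{maintheorem}\label{thmB}
For every $k\geq 1$ and every $n\geq 2g_k+1$, the group $\BI_n$ is of type $\F_k$.
\end{maintheorem}

Finally, we return to the period mapping. Each component of its branch locus is an infinite-sheeted cover of the moduli space of hyperelliptic curves. In a range of dimensions, it is nevertheless as finite as an algebraic variety.

\begin{maintheorem}\label{thmC}
For $g\geq g_k$, each component of the locus of hyperelliptic curves in Torelli space is homotopy equivalent to a CW complex with finite $k$-skeleton.
\end{maintheorem}

\textbf{Outline of paper.} Section 2 collects the facts we need about $\SI_g$. Section 3 sets up a calculus for the spheres that obstruct type $\F_k$, and Section 4 develops the theory of escaping characters. Section 5 proves that two complexes are highly connected. In Section 6 we study the Birman exact sequence, and in Section 7 we prove Theorems A, B and C.

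\textbf{Conventions.} An integer $k\geq1$ is fixed throughout. A \emph{sphere} is a map from $S^{k-1}$, which we always take to be cellular, and it \emph{dies} if it is nullhomotopic. For $k=1$, a sphere is a pair of points. The attaching sphere of a $k$-cell $c$ is written $\partial c$. A \emph{$G$-complex} is a CW complex whose cells are freely permuted by $G$; it is \emph{$G$-finite} if there are finitely many orbits of cells. We write $\E G$ for a contractible $G$-complex. We use freely that braid groups and arithmetic groups \cite{BS} are of type $\F_j$ for all $j$, and that type $\F_j$ is preserved by extensions.

\section{The hyperelliptic Torelli group}

In this section we fix notation and describe two kinds of stabilizer in $\SI_g$. Background may be found in \cite{FM,BM,BMP}.

\subsection{The symplectic representation}

Let $S_m$ be a closed surface of genus $m\geq2$ with hyperelliptic involution $\iota$. Let $G_m$ be the group of mapping classes of homeomorphisms that commute with $\iota$ and fix each of its fixed points. By Birman--Hilden \cite{BH}, the quotient $G_m/\langle\iota\rangle$ is the pure mapping class group of the sphere $S_m/\iota$ with its $2m+2$ branch points.

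Let $\Gamma_m$ be the level 2 subgroup of $\Sp_{2m}(\Z)$. A'Campo \cite{AC} proved that the pure braid group of a disk with $2j+1\geq3$ marked points acts on the homology of the branched double cover as the whole of $\Gamma_j$. In particular, we have an exact sequence
\[1\longrightarrow\SI_m\longrightarrow G_m\longrightarrow\Gamma_m\longrightarrow1.\]

Write $T_c$ for the Dehn twist about a curve $c$, and $t_y$ for the transvection along a homology class $y$. For primitive $a$, let $U_a\leq\Gamma_m$ consist of the elements that fix $a$ and act trivially on $a^\perp/a$. These are the products $t_{a+w}t_w^{-1}t_a^{2j-1}$ with $w\in2a^\perp$ and $j\in\Z$. Recording $w$ modulo $a$ exhibits $U_a$ as a central extension of $2(a^\perp/a)$ by $\langle t_a^2\rangle$.

\begin{lemma}\label{bddgen}
Let $m\geq3$, let $\langle a,b\rangle=1$, and let $L\cong\Gamma_{m-1}$ be the subgroup of $\Gamma_m$ fixing $a$ and $b$. Every element of $L$ is a product of a bounded number of elements of $U_a\cup U_b$ and one element of a fixed finite subset of $L$. In particular, $L\cap\langle U_a,U_b\rangle$ has finite index in $L$.
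\end{lemma}

\begin{proof}
Let $w$ be orthogonal to $a$ and $b$, and choose $u\in U_a$ with $u(b)=b+2w$. Then
\[t_w^{8j}=\bigl(t_{b+2w}^{2j}t_{2w}^{-2j}\bigr)^{-1}\cdot u\cdot t_b^{2j}\cdot u^{-1}\]
is a product of four elements of $U_a\cup U_b$. By Tavgen's theorem \cite{Tav}, in the form recorded in \cite{Gai}, the group $\Sp_{2m-2}(\Z)$ is a product $\langle t_{w_1}\rangle\cdots\langle t_{w_n}\rangle$. Write an element of $L$ in this way, divide each exponent by $8$, and move the remainders to the right by conjugating. We obtain $n$ factors of the form $t_w^{8j}$, followed by one of finitely many elements, which must lie in $L$.
\end{proof}

\subsection{The Birman exact sequence}\label{birman}

An arc joining two branch points lifts to a nonseparating curve. For $g\geq2$, choose $r\geq0$ disjoint such arcs in $S_{g+r}/\iota$, with lifts $c_1,\dots,c_r$. Let $G_{g,r}\leq G_{g+r}$ be the subgroup preserving each $c_i$ with its orientation, and put $\SI_{g,r}=G_{g,r}\cap\SI_{g+r}$. Thus $\SI_{g,0}=\SI_g$.

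Number the curves defining $G_{g,r+1}$ as $c_0,\dots,c_r$. Collapsing the arc under $c_0$ to a marked point, and then forgetting that point, gives the Birman exact sequence
\[1\longrightarrow F\longrightarrow G_{g,r+1}/\langle T_{c_0}^2\rangle\longrightarrow G_{g,r}\longrightarrow1.\]
Here $F$ is the fundamental group of the complement in $S_{g+r}$ of $c_1,\dots,c_r$ and the fixed points of $\iota$. It is free of finite rank.

Let $E_{g,r}$ be the preimage of $\SI_{g,r}$. Identify $H_1(S_{g+r})$ with $c_0^\perp/c_0$, and let $V$ be the subgroup orthogonal to $c_1,\dots,c_r$. Elements of $E_{g,r}$ act on homology through $U_{c_0}/\langle t_{c_0}^2\rangle$ and fix each $c_i$. This gives a homomorphism $\pi:E_{g,r}\to2V$. Pushing a point along $\gamma$, and its conjugate along $\iota\gamma$, has image $\pm2[\gamma]$, so $\pi(F)=2V$. We therefore have two exact sequences
\begin{equation}\label{twoseq}
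1\to F\to E_{g,r}\to\SI_{g,r}\to1,\qquad 1\to\SI_{g,r+1}\to E_{g,r}\xrightarrow{\ \pi\ }2V\to1.
\end{equation}
By induction on $r$, the equality $\pi(F)=2V$ also shows that $G_{g,r}$ maps onto the subgroup of $\Gamma_{g+r}$ fixing the classes $c_1,\dots,c_r$.

\subsection{Triple disks}

A \emph{triple disk} is a disk in $S_g/\iota$ containing exactly three branch points. Its preimage is a one-holed torus, whose homology we call the \emph{plane} of the disk.

\begin{lemma}\label{triple}
Consider $p\leq g-2$ disjoint triple disks. Their stabilizer in $\SI_g$ is an extension of $\SI_{g-p}$ by $\Z^p$. Their $\SI_g$-orbit is determined by their planes and the branch points they contain.
\end{lemma}

\begin{proof}
Collapsing the tori to points maps the stabilizer in $G_g$ onto $G_{g-p}$, with kernel a product of $p$ pure braid groups on three strands. Each factor acts on its plane as $\Gamma_1$, with kernel generated by the boundary twist. This proves the first claim. It also shows that the stabilizer in $G_g$ maps onto the stabilizer $\Gamma_1^p\times\Gamma_{g-p}$ of the planes. The second claim follows, since $G_g$ is transitive on systems of disks containing given branch points.
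\end{proof}

\section{Spheres in classifying spaces}

This section contains the general tools we use to recognize groups of type $\F_k$. We rely on three standard facts, for which see \cite{Bro} and \cite[Chapters 6 and 7]{Geo}.

\begin{itemize}
\item[(F1)] Equivariant maps from a $G$-complex to $\E G$ exist, extend from subcomplexes, and are unique up to equivariant homotopy. On a $G$-finite complex, such maps and homotopies land in $G$-finite subcomplexes.
\item[(F2)] A group $G$ is of type $\F_k$ if and only if $\E G^{(k)}$ maps equivariantly to a $G$-finite complex. In that case every $G$-finite complex embeds in a $(k-1)$-connected one.
\item[(F3)] If $H$ acts without inversions on a complex $\Y$, then $\E H\times\Y$ is equivariantly homotopy equivalent to a complex over $\Y$ with cells $\tau\times e$. Here $\tau$ is a cell of $\Y$ and $e$ is a cell of any chosen model for $\E H_\tau$.
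\end{itemize}

\subsection{Small subgroups}

We call a subgroup $H\leq G$ \emph{small in $G$} if $\E H^{(k)}$ maps $H$-equivariantly to a $G$-finite complex. Thus $G$ is of type $\F_k$ exactly when it is small in itself.

\begin{lemma}\label{borel}
Let $H\leq G$ act cocompactly and without inversions on $\Y$. Suppose that all cell stabilizers are of type $\F_{k-1}$, and that vertex stabilizers are small in $G$. Then the $k$-skeleton of $\E H\times\Y$ maps $H$-equivariantly to a $G$-finite complex. If $\Y$ is $(k-1)$-connected, then $H$ is small in $G$.
\end{lemma}

\begin{proof}
Apply (F3), using models with $H_\tau$-finite $(k-1)$-skeleta. Map the $k$-skeleta of the vertex spaces into a $G$-finite subcomplex of $\E G$. Only finitely many orbits of cells of dimension at most $k$ remain, and we extend over them by (F1). If $\Y$ is $(k-1)$-connected, then $\E H^{(k)}$ maps equivariantly to the $k$-skeleton of $\E H\times\Y$.
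\end{proof}

\subsection{Closed sets of spheres}\label{closed}

Let $N\lhd G$ be of type $\F_{k-1}$, and choose $\E N$ with $N$-finite $(k-1)$-skeleton $K$. Given a set $\A$ of spheres in $K$, form $K_\A$ by attaching a free $N$-orbit of $k$-cells along each of them. The \emph{closure} of $\A$ is the set of spheres dying in $K_\A$. A \emph{sum} of closed sets is the closure of their union.

A closed set is \emph{bounded} if all its members die in a single $N$-finite subcomplex of $\E N$. Equivalently, it lies in the closure of a finite set. By (F2), the group $N$ is of type $\F_k$ exactly when the set of all spheres is bounded.

Fix a finite symmetric set of \emph{letters} in $G$ whose image generates $G/N$. For each letter $s$, choose a cellular map $\varphi_s:K\to K$ with $\varphi_s(nx)=sns^{-1}\varphi_s(x)$. For a word $w$, let $\varphi_w$ be the corresponding composite, and let $w\A$ be the closure of $\varphi_w(\A)$. This operation preserves sums and boundedness. It depends on the word $w$, and not only on its image in $G/N$.

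The next proposition is a higher-dimensional relative of the finite L-presentations used by Day--Putman \cite{DP}.

\begin{proposition}\label{generation}
Suppose that $G$ is of type $\F_k$ and $G/N$ is of type $\F_{k+1}$. Then there is a bounded set $\A_0$ such that $\sum_w w\A_0$ contains every sphere.
\end{proposition}

\begin{proof}
Let $B$ be a $k$-connected, $(G/N)$-finite simplicial complex. Choose a $(k-1)$-connected, $G$-finite simplicial complex $X$ with an equivariant simplicial map $p:X\to B$. We may assume that $K$ maps $N$-equivariantly into the fiber over some vertex $\tau_0$, by beginning the construction of $X$ with a simplicial model for $K$ over each vertex in the orbit of $\tau_0$. By induction on dimension, enlarge the preimages $p^{-1}(\tau)$ of closed simplices to $(k-2)$-connected, $N$-finite complexes $X_\tau$, compatibly with the action of $G$ and with inclusions of faces.

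Let $\tau$ run over orbit representatives, including $\tau_0$. Choose cellular $N$-maps $i_\tau:K\to X_\tau$ and $r_\tau:X_\tau\to\E N$, with $i_{\tau_0}$ landing in $p^{-1}(\tau_0)$. Write each face of $\tau$ as $w\tau'$, for a word $w$ and a representative $\tau'$. By (F1), some $N$-finite subcomplex $A\supset K$ contains the images of the $r_\tau$, together with homotopies
\[r_\tau i_\tau\simeq\mathrm{id},\qquad\varphi_s\varphi_{s^{-1}}\simeq\mathrm{id},\qquad r_\tau\circ w\simeq\varphi_w\circ r_{\tau'}\]
defined on $(k-1)$-skeleta. Let $\A_0$ be the set of spheres dying in $A$, and put $\A=\sum_w w\A_0$. We regard $A^{(k)}$ as part of $K_\A$. Each $\varphi_w$ extends over $K_\A$, and by the second homotopy it induces a bijection on $\pi_{k-1}$.

Attach a $k$-cell to $X_\tau$ along every sphere whose image under $r_\tau$ dies in $K_\A$. Then, successively for $j\geq k$, attach a cell along every map from $S^j$. Call the result $\overline X_\tau$, and extend the definition to all simplices by equivariance. By the first homotopy, $r_\tau$ identifies $\pi_{k-1}(\overline X_\tau)$ with $\pi_{k-1}(K_\A)$, and the other homotopy groups vanish. By the third, inclusions of faces induce weak equivalences between the $\overline X_\tau$.

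The homotopy colimit of the $\overline X_\tau$ is therefore a quasi-fibration over $B$ \cite[\S1]{Qui}. As $B$ is $k$-connected, a sphere in a fiber that dies in the total space already dies in that fiber. For any sphere $\sigma$ in $K$, the sphere $i_{\tau_0}\sigma$ dies in $X$, which is equivalent to the homotopy colimit of the $p^{-1}(\tau)$. So it dies in $\overline X_{\tau_0}$, and $\sigma\simeq r_{\tau_0}i_{\tau_0}\sigma$ dies in $K_\A$.
\end{proof}

\section{Escaping characters}

For a group of type $\F_k$, the invariant $\Sigma^k$ of Bieri--Renz and Renz \cite{BR,Renz} decides which kernels of maps to $\Z^d$ are of type $\F_k$. In this section we develop a substitute that does not presuppose type $\F_k$. For groups of finite type, statements like Lemma~\ref{combine} and Proposition~\ref{descent} are due to Meier--Meinert--VanWyk \cite{MMV}.

\subsection{Escapes and pushes}

Let $\chi:E\to\R$ be a homomorphism. Every $E$-complex has a continuous \emph{height} $h$ with $h(ex)=\chi(e)+h(x)$. Equivariant maps between $E$-finite complexes change heights by a bounded amount.

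An \emph{escape} of an $E$-finite complex $Z$ is an equivariant map $\eta$ from $Z\times[0,\infty)$ to an $E$-finite complex such that $h(\eta(x,t))-h(x)\to\infty$ uniformly in $x$. By (F1), we may take the target inside $\E E$ and prescribe $\eta(\cdot,0)$. We say that $\chi$ \emph{$k$-escapes}, or simply \emph{escapes}, if every $E$-finite complex of dimension at most $k$ has an escape. This property is invariant under automorphisms of $E$ and positive scaling. Every nonzero character $0$-escapes.

Suppose that $Z$ has an equivariant self-map $\Psi$ raising $h$ by at least $1$. Then it has an escape: take a homotopy in $\E E$ between the identity and $\Psi$, and concatenate its composites with the powers of $\Psi$. In particular, \emph{a character that is nonzero on a central element escapes}.

\begin{lemma}\label{combine}
Let $E$ act without inversions on a simplicial complex $\Y$ that receives an equivariant map from a $(k-1)$-connected complex. If the restriction of $\chi$ to the stabilizer of each simplex of dimension at most $k$ escapes, then $\chi$ escapes.
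\end{lemma}

\begin{proof}
First note that, for an escaping character, an escape on a subcomplex extends to the whole complex. Indeed, for a $j$-cell $c$, the data on $c\times0\cup\partial c\times[0,\infty)\cong\R^j$ form a map into an $E$-finite complex with $h\to\infty$ at infinity. A homotopy that changes heights boundedly moves it into the $k$-skeleton. Composing with an escape of that skeleton extends it over $\R^j\times[0,\infty)\cong c\times[0,\infty)$, still with $h\to\infty$.

Now let $Z$ be $E$-finite of dimension at most $k$. We may assume that it is simplicial, with an equivariant simplicial map to $\Y$. For a simplex $\tau$ of $\Y$, let $Z_\tau$ be the subcomplex of the barycentric subdivision spanned by the simplices whose images contain $\tau$. It is $E_\tau$-finite. The $Z_\tau$ cover $Z$, and $Z_\tau\cap Z_{\tau'}$ is $Z_{\tau\cup\tau'}$ or empty. By downward induction on $\dim\tau$, and for one $\tau$ in each orbit, extend the escape already given on $\bigcup_{\tau'\supsetneq\tau}Z_{\tau'}$ to an $E_\tau$-equivariant escape of $Z_\tau$. Only finitely many orbits of $\tau$ occur, so these assemble to an escape of $Z$.
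\end{proof}

Let $W$ be an $E$-finite complex of dimension at most $k$. A \emph{$\chi$-push} is an equivariant cellular map $\Psi:W\to W$ that raises $h$ by at least $1$, and whose restriction to $W^{(k-1)}$ is equivariantly homotopic in $W$ to the inclusion. The square of a $\chi$-push is a push for all nearby characters. The next lemma is a version of the Bieri--Renz argument; compare \cite{FGS}.

\begin{lemma}\label{compress}
Let $\pi:E\to\R^d$ be a homomorphism and $p:W\to\R^d$ an equivariant map. Let $\delta(x)$ be the distance from $p(x)$ to a nonempty closed convex set. Let $\Theta$ be a compact set of unit functionals containing the inward normals of that set. Suppose that $W$ has a $\theta\pi$-push for each $\theta\in\Theta$. Then there is $R$ such that, for all $r\geq0$ and $j<k$, two maps $S^j\to\{\delta\leq r\}$ that are homotopic in $W$ are homotopic in $\{\delta\leq r+R\}$.
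\end{lemma}

\begin{proof}
We measure all sizes through $p$. By compactness, finitely many pushes suffice. Let $\lambda$ bound the diameters of cells and of the tracks of the homotopies belonging to these pushes. If $\Psi$ is the push for $\theta$, then $\theta p$ never falls more than $\lambda$ below its initial value along the concatenated homotopy from the inclusion to $\Psi^n$, whatever $n$ is.

By induction over skeleta, we construct a cellular map $f:W\to W$ of bounded displacement, and a homotopy $\eta$ with bounded tracks from the inclusion of $W^{(k-1)}$ to $f$. They need not be equivariant. We require that, on $W^{(j)}$, the map $f$ decreases $\delta$ by at least
\[D_j=1+(k-j)(3\lambda+3)\]
wherever $\delta$ is large.

Given a $j$-cell $c$, let $\theta$ be the direction of steepest descent of the distance at one of its points, or any member of $\Theta$ if the distance there is zero. Let $\Psi$ be the push for $\theta$. The disk $c\cup\eta(\partial c)$ has bounded size, and its boundary is $f(\partial c)$. Apply $\Psi^n$ to this disk, and attach the homotopy from $f(\partial c)$ to $\Psi^nf(\partial c)$. This defines $f$ on $c$, and for $j<k$ the same homotopy extends $\eta$. For a large $n$ independent of $c$, the pushed disk gains more than $D_0+1$ in the direction $\theta$, while the attached collar loses at most $\lambda$ from what $f(\partial c)$ had gained. Far from the convex set, $\delta+\theta p$ varies by less than $1$ on sets of a given size. This gives the required estimate.

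For large $n$, the map $f^n$ carries a given homotopy into a fixed sublevel set of $\delta$. The concatenated homotopies $\eta$ join its two ends to the original maps within $\{\delta\leq r+R\}$.
\end{proof}

\subsection{Inert elements}

Call $f\in E$ \emph{inert} if every $E$-finite subcomplex $B\subset\E E$ lies in another in which each sphere $\sigma$ of $B$ is homotopic to $f\sigma$. By (F1), this does not depend on the model.

Suppose that $F\lhd E$ is free of finite rank and $E/F$ is of type $\F_{k-1}$. Then $E$ is of type $\F_{k-1}$, and \emph{every element of $F$ is inert}. Indeed, (F3) gives a model for $\E E$ over $\E(E/F)$ whose fibers are trees. The part over an $(E/F)$-finite $(k-1)$-skeleton is $E$-finite, and it projects to that skeleton by an $F$-invariant homotopy equivalence.

Now let $E$ be of type $\F_{k-1}$, and let $f$ be inert with $\chi(f)>0$. Take $X=\E E$ with $E$-finite $(k-1)$-skeleton. Fix an $E$-finite $Z$, with $X^{(k-1)}\subset Z\subset X^{(k)}$, in which every sphere $\sigma$ is homotopic to $f\sigma$. For a subcomplex $W$, let $W[D]$ be its largest subcomplex on which $h\geq D$.

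A sphere $\sigma$ is \emph{anchored} in $Z[D]$ if it is homotopic there to $e\sigma$ for some $e$ with $\chi(e)>0$. It is then homotopic there to $e^n\sigma$ for all $n\geq0$. Let $\overline Z[D]$ be the result of attaching a $k$-cell along every anchored sphere. Every sphere is anchored in some $Z[D]$, and this has two consequences.

\begin{itemize}
\item[(A1)] If $Z\subset W\subset X^{(k)}$ with $W$ being $E$-finite, there is $\lambda$ such that, for every $D$, the inclusion $Z[D]\to\overline Z[D-\lambda]$ extends over $W[D]$.
\item[(A2)] If $\sigma$ is homotopic in $\overline Z[D]$ to $e\sigma$ with $\chi(e)>0$, then $\sigma$ dies in $\overline Z[D]$.
\end{itemize}
For (A1), anchor the attaching spheres of the finitely many orbits of extra cells. For (A2), note that $\sigma\simeq e^n\sigma$, which is anchored in $Z[D]$ for large $n$.

\begin{proposition}\label{equiv}
In this setting, the following are equivalent.
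\begin{enumerate}
\item The character $\chi$ escapes.
\item It $(k-1)$-escapes, and for some $\lambda$ every sphere in $Z[0]$ dies in $\overline Z[-\lambda]$.
\item Some $E$-finite $W$ with $Z\subset W\subset X^{(k)}$ has a $\chi$-push.
\end{enumerate}
If (3) holds for $W$, it holds for every larger $E$-finite subcomplex of $X^{(k)}$.
\end{proposition}

\begin{proof}
Assume (1), and let $\sigma$ lie in $Z[0]$. Apply a fixed escape of $Z$ to a homotopy from $\sigma$ to $f\sigma$, and attach the tracks of its two ends. The result is a homotopy in $W[-\lambda_0]$, where $W$ and $\lambda_0$ depend only on the escape. Now (A1) and (A2) give (2).

Assume (2). Its first part provides equivariant cellular self-maps $\Psi$ of $X^{(k-1)}$ that raise $h$ as much as we like. Write $h_c$ for the maximum of $h$ on a cell $c$. By the second part and translation, we may choose $\Psi$ so that $\Psi(\partial c)$ dies in $\overline Z[h_c+1]$ for every $k$-cell $c$ of $Z$. These nullhomotopies use finitely many orbits of anchored spheres. Choose $W$ to contain disks bounding those spheres, and an equivariant homotopy $\eta$ from the inclusion to $\Psi$.

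Say that a sphere has \emph{level $D$} if it dies in $Z[D]\cup W[D']$ for every $D'$. A sphere that is anchored in $Z[D]$ and dies in $W$ has level $D$. Hence $\Psi(\partial c)$ has level $h_c+1$ for each $k$-cell $c$ of $Z$, and every sphere dying in $W$ has some level. Moreover, if $\sigma$ has level $D$, then $\Psi\sigma$ has level $D+1$. To see this, extend $\Psi$ over the $k$-cells of $Z[D]$ by what we have just shown, and over each very high $k$-cell $c$ of $W$ by the very high disk $c\cup\eta(\partial c)$. So for large $n$, the sphere $\Psi^n(\partial c)$ dies in $W[h_c+1]$ for every $k$-cell $c$ of $W$. Thus $\Psi^n$ extends to a push, proving (3).

Finally, let $\Psi$ be a push on $W$, and let $c$ be a $k$-cell of a larger $W'$. In some $Z[D]$, the sphere $\partial c$ is homotopic to $f^m\partial c$ for all $m\geq0$. So $\Psi^n(\partial c)$ is homotopic above height $D+n$ to $f^m\Psi^n(\partial c)$, which for large $m$ dies above that height in $W'$. A power of $\Psi$ therefore extends to a push on $W'$. In particular $W'$ has an escape. Every $E$-finite $k$-complex maps to some such $W'$, so (1) holds.
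\end{proof}

It follows that, in a finite-dimensional space of characters, escaping is an open condition at each character that is nonzero on an inert element. A compact set of such escaping characters has pushes on a common complex $W$.

\subsection{Descending to a subgroup}

Central elements will only be available in a group larger than the one that interests us. The following proposition lets us return to the smaller group.

\begin{proposition}\label{descent}
Let $F\leq E$ be normal subgroups of $E^+$, where $F$ is free of finite rank, $E/F$ is of type $\F_{k-1}$, and $E^+/E\cong\Z$. Let $\chi$ be a character of $E$ that is nonzero on $F$ and extends to $E^+$. If all of its extensions escape, then $\chi$ escapes.
\end{proposition}

\begin{proof}
By induction on $k$, we may assume that $\chi$ $(k-1)$-escapes. Choose $f\in F$, $X$ and $Z$ as above. We verify the second part of Proposition~\ref{equiv}(2).

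As a model for $\E E^+$, take the bi-infinite mapping telescope $Y$ of a cellular self-map of $X$ that realizes a generator of $E^+/E$. Let $\alpha:Y\to\R$ be the telescope coordinate, and let $h$ be a height for one extension of $\chi$. The slice $\alpha=n$ contains a copy $Z_n$ of $Z$. Let $Y_0$ be the union of the $Z_n$ and all cells of dimension at most $k$ that do not lie in a slice. It is $E^+$-finite, and every other $k$-cell of $Y$ lies in a slice.

Each slab $n\leq\alpha\leq n+1$ retracts $E$-equivariantly onto either end. Combining these retractions with (A1), we find a constant $C>0$, independent of $n$ and $D$, with the following property. The closed cells of $Y_0$ in the slab that meet $\{h\geq D\}$ can be mapped into the copy of $\overline Z[D-C]$ at the chosen end. The map is the inclusion on that end, and agrees with the equivariant retraction on the $(k-1)$-skeleton.

Let $\Omega_\lambda$ be the largest subcomplex of $Y_0$ on which $h\geq C|\alpha|-\lambda$, with a $k$-cell attached along each anchored sphere of each of its slices. We claim that a sphere of the slice $\alpha=0$ that dies in $\Omega_\lambda$ dies in $\overline Z_0[-\lambda]$. A nullhomotopy meets finitely many slabs. Map the outermost one to its inner end, which by the choice of $C$ keeps us inside $\Omega_\lambda$. By equivariance and (A2), anchored spheres of the outer end go to spheres that die in the inner end, so this map extends over the attached cells. Repeating the process proves the claim.

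The inward normals of the convex cone $\{h\geq C|\alpha|\}\subset\R^2$ correspond to positive multiples of extensions of $\chi$. They have pushes on a common $W\supset Y_0$. Let $\sigma$ be a sphere in $Z_0[0]$. By Lemma~\ref{compress}, it is homotopic to $f\sigma$ in $W$ within a uniformly bounded distance of the cone. Applying (A1) in each slice gives a homotopy in $\Omega_\lambda$, with $\lambda$ independent of $\sigma$. So $\sigma$ is homotopic in $\Omega_\lambda$ to every $f^n\sigma$, and hence dies there. The claim finishes the proof.
\end{proof}

\section{Complexes of arcs and disks}

In this section we prove the two connectivity results that we need. The first uses the link arguments of Hatcher--Wahl \cite{HW} and Bux--Fluch--Marschler--Witzel--Zaremsky \cite{BFMWZ}. The second follows Putman's treatment of vanishing subsurfaces \cite{Put}.

\textbf{Colored arcs.} Let $\Sigma$ be a compact surface of genus zero with finitely many interior marked points, and let $Q_1,\dots,Q_s$ be disjoint sets of marked points. We consider two cases.
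\begin{itemize}
\item In the \emph{free} case $|Q_i|\geq2$. An arc of color $i$ is an embedded arc with endpoints in $Q_i$, whose marked points are exactly those of $Q_i$.
\item In the \emph{based} case $|Q_i|=1$. We are given a base, which is either another marked point or a finite nonempty subset of $\partial\Sigma$. An arc of color $i$ joins $Q_i$ to the base and contains no other marked point.
\end{itemize}
Let $\D$ be the complex whose simplices are sets of isotopy classes of arcs that have distinct colors and are disjoint away from the base.

\begin{lemma}\label{arcs}
If $j\geq-1$ and $s\geq2j+3$, then $\D$ is $j$-connected.
\end{lemma}

\begin{proof}
We induct on $j$, the case $j=-1$ being clear. The link of a vertex of color $s$ is a complex of the same kind with $s-1$ colors, on the surface cut along that arc. It is $(j-1)$-connected. Such vertices are pairwise nonadjacent, so it suffices to contract in $\D$ a finite subcomplex $M$, of dimension at most $j$, with no vertex of color $s$.

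Represent the vertices of $M$ by geodesic arcs, so that adjacent vertices are disjoint. Choose an arc $\beta$ of color $s$ crossing them transversely at distinct points, and orient it to begin in $Q_s$. Consider the first crossing along $\beta$, say with $\gamma$, and let $\epsilon$ be the segment of $\beta$ leading back from it to the preceding marked point. Push $\gamma$ along $\epsilon$ and across that point to obtain $\gamma'$.

The link of $\gamma$ in $M$ has dimension at most $j-1$. It lies in the complex on the surface cut along $\gamma\cup\epsilon$, with the other $s-2$ colors. That complex is $(j-1)$-connected, and it maps to the links of both $\gamma$ and $\gamma'$. So replacing $\gamma$ by $\gamma'$ does not change the homotopy class of $M\to\D$. After finitely many steps no crossings remain, and $M$ maps into the star of $\beta$.
\end{proof}

\textbf{Disks orthogonal to a class.} Suppose that $2g+2\geq10k+5$, and fix disjoint sets $Q_1,\dots,Q_{2k+1}$, each of five branch points in $S_g/\iota$. For $v\in H_1(S_g)$, define a complex $\X_v$ as follows. A vertex of color $i$ is an isotopy class of triple disks whose branch points lie in $Q_i$ and whose plane is orthogonal to $v$. Simplices are sets of disjoint disks of distinct colors.

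\begin{lemma}\label{disks}
The complex $\X_v$ is $(k-1)$-connected.
\end{lemma}

\begin{proof}
We first show that a disk whose branch points are exactly $Q_i$ contains a vertex of $\X_v$. The preimage of the disk has genus 2, and the projection of $v$ to its homology is a multiple of a primitive class $v_0$. Modulo 2, the class $v_0$ agrees with a lift of a curve surrounding two or four branch points. The group $\Gamma_2$ is transitive on the primitive vectors in each class modulo 2. So by A'Campo's theorem, $v_0$ itself is a lift of such a curve. There is a triple disk disjoint from that curve, and it is a vertex of $\X_v$.

Let $\Y$ have as vertices both the vertices of $\X_v$ and the free colored arcs for the sets $Q_i$, with simplices again given by disjoint objects of distinct colors. Choosing a vertex of $\X_v$ in a neighborhood of each arc defines a simplicial retraction $\Y\to\X_v$. By Lemma~\ref{arcs}, the subcomplex $\D$ of arcs is $(k-1)$-connected. The arcs adjacent to a given $p$-simplex of $\X_v$ form a complex with $2k-p$ colors, which is $(k-p-2)$-connected. Adjoining the simplices of $\X_v$ in order of dimension shows that $(\Y,\D)$ is $(k-1)$-connected. Hence $\Y$ and its retract $\X_v$ are $(k-1)$-connected.
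\end{proof}

\section{Finiteness in the Birman exact sequence}

We will prove by induction on $k$ that $\SI_{g,r}$ is of type $\F_k$ for all $g\geq g_k$ and $r\geq0$. For $k=0$ there is nothing to prove. Note that $g_0=2$ and $g_k=g_{k-1}+7k+2$. For the rest of the paper we assume:
\begin{equation}\tag{$*$}
\SI_{g,r}\text{ is of type }\F_{k-1}\text{ for all }g\geq g_{k-1}\text{ and }r\geq0.
\end{equation}
In this section we apply Section 4 to the sequences (\ref{twoseq}). We regard a functional on $V$ as a character of $E_{g,r}$ by means of $\pi$. If it is nonzero, then it is nonzero on $F$.

\begin{theorem}\label{allescape}
If $g\geq g_{k-1}+7k+1$, then every nonzero $\chi\in\Hom(V,\R)$ escapes for $E_{g,r}$.
\end{theorem}

\begin{proof}
We divide the proof into three steps.

\textbf{Step 1: reduction to a generic character.} As in \cite{EH,CEP}, we move characters using the arithmetic group. By $(*)$ and Proposition~\ref{equiv}, the rays of characters that do not escape form a closed set. By Section~\ref{birman}, this set is invariant under $t_y^2$ for every $y\in V$.

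Let $V_0$ be the span of $c_1,\dots,c_r$, which is the radical of $V$. If $y\notin V_0$ and $\chi(y)\neq0$, the rays through $\chi\circ t_y^{2n}$ converge to the two rays through $\pm\langle\cdot,y\rangle$ as $n\to\pm\infty$. These limits are dense among the rays vanishing on $V_0$. So if one nonzero character fails to escape, then all those vanishing on $V_0$ fail. We may therefore assume that the kernel of $\chi$ in $V$ is exactly $V_0$.

\textbf{Step 2: fixing more curves.} Suppose that we enlarge our system of arcs by $p$ further disjoint arcs, with lifts $d_1,\dots,d_p$. The stabilizer of the new curves in $E_{g,r}$ is a copy of $E_{g-p,r+p}$. If $p\leq6k$, at least $4k+2$ branch points remain unused. Choose $2k+1$ pairs of them. The stabilizer acts on the resulting complex of free colored arcs in the complement of the system, which is $(k-1)$-connected by Lemma~\ref{arcs}. A simplex of dimension at most $k$ adds between $1$ and $k+1$ arcs to the system. By repeated use of Lemma~\ref{combine}, it suffices to show that $\chi$ escapes for
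\[E=E_{g-p,r+p},\qquad 6k+1\leq p\leq7k+1.\]
By $(*)$, the quotient of $E$ by its point-pushing subgroup is of type $\F_{k-1}$. By Step 1, $\chi$ is nonzero on every nonempty signed sum of distinct $d_i$.

\textbf{Step 3: adjoining twists.} Put $d_0=c_0$, and collapse the arcs under $d_0,\dots,d_p$ to marked points $x_0,\dots,x_p$. Let $\Delta$ be a disk that contains the $x_i$ for $i$ in a nonempty set $I$, and misses all other marked points and arcs. Its boundary lifts to two curves with classes $\pm y$, where $y=\sum_{i\in I}\pm d_i$. Let $T_\Delta$ be the product of the twists about these two curves. It acts on homology as $t_y^2$.

Let $E^+\leq G_{g-p,r+p+1}/\langle T_{c_0}^2\rangle$ be generated by $E$ and all the $T_\Delta$. The transvections just described commute with each other and with the image of $E$. So $E^+/\ker\pi$ is abelian, and $E^+/E$ is free abelian of finite rank. Every extension of $\chi$ to an intermediate subgroup therefore extends to $E^+$. Applying Proposition~\ref{descent} along a chain with infinite cyclic quotients, it suffices to show that each extension $\widetilde\chi$ to $E^+$ escapes.

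The image of $E^+$ contains $t_y^2$ for every $y$ in the span of $d_0,\dots,d_p$, and $q(y)=\widetilde\chi(t_y^2)$ is a quadratic form on that span. For $y$ in the span of $d_1,\dots,d_p$, the definition of $\pi$ gives
\begin{equation}\label{quad}
q(d_0+y)=q(y)+2\chi(y).
\end{equation}
If some $q(d_i)\neq0$, then $\widetilde\chi$ is nonzero on the central element $T_{d_i}^2$, and we are done. Otherwise $q(d_i-d_j)=-q(d_i+d_j)$. Form a graph on $\{1,\dots,p\}$ by joining $i$ and $j$ when this number is nonzero, and choose a maximal matching.

\textbf{Case 1:} the matching has at least $2k+1$ edges. Use the matched pairs $\{x_i,x_j\}$ as colors for a free complex $\D$, which is $(k-1)$-connected. Let $\Delta$ be a neighborhood of one arc of a simplex. Then $T_\Delta$ is central in the stabilizer of that simplex, and $\widetilde\chi(T_\Delta)\neq0$. Lemma~\ref{combine} applies.

\textbf{Case 2:} the matching has at most $2k$ edges. The set $J$ of unmatched indices has at least $2k+1$ elements, and $q$ vanishes on the span of the $d_j$ with $j\in J$. Let $\Y$ be the order complex of the poset of isotopy classes of disks $\Delta$ for which $\{0\}\subsetneq I\subset J\cup\{0\}$. By (\ref{quad}), each has $\widetilde\chi(T_\Delta)\neq0$, and $T_\Delta$ is central in the stabilizer of any chain containing $\Delta$. The based complex with base $x_0$ and colors $\{x_j\}$, $j\in J$, is $(k-1)$-connected. Taking regular neighborhoods maps its barycentric subdivision equivariantly to $\Y$. Again Lemma~\ref{combine} applies.
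\end{proof}

\begin{corollary}\label{relative}
Let $g\geq g_{k-1}+7k+1$.
\begin{enumerate}
\item If $\SI_{g,r}$ is of type $\F_k$, then so is $\SI_{g,r+1}$.
\item Let $x$ lie in the kernel of $G_{g,r+1}\to G_{g,r}$. Every $\SI_{g,r+1}$-finite subcomplex $B$ of $\E G_{g+r+1}$ lies in another in which each sphere $\sigma$ of $B$ is homotopic to $x\sigma$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{allescape} and Proposition~\ref{equiv}, every sufficiently large $E_{g,r}$-finite subcomplex $W$ of the $k$-skeleton of $\E E_{g,r}$ has pushes for all nonzero characters of $V$. Apply Lemma~\ref{compress} to $\pi$ and the convex set $\{0\}$. The sublevel sets of $\delta$ are cocompact for $\ker\pi=\SI_{g,r+1}$.

In (1), the group $E_{g,r}$ is of type $\F_k$, so we may take $W$ to be $(k-1)$-connected. The sublevel filtration is then essentially $(k-1)$-connected, and Brown's criterion \cite{Bro} applies.

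In (2), the image of $x$ is inert, so we may assume that $\sigma\simeq x\sigma$ in $W$ for every sphere. If $\sigma$ lies in a given sublevel set, Lemma~\ref{compress} confines this homotopy to a fixed larger one. This proves the statement in $\E E_{g,r}$. To transfer it, choose $\SI_{g,r+1}$-equivariant maps $i$ and $j$ to and from that complex. By (F1), the homotopies $\sigma\simeq ji\sigma\simeq j(xi\sigma)\simeq xji\sigma\simeq x\sigma$ all lie in one $\SI_{g,r+1}$-finite subcomplex.
\end{proof}

\section{Finiteness of the hyperelliptic Torelli group}

We now complete the induction. Fix $g\geq g_k$, and write $G=G_g$, $N=\SI_g$ and $\Gamma=\Gamma_g$. By $(*)$, the group $N$ is of type $\F_{k-1}$. Fix a triple disk $\Delta$, and let $a$ and $b$ be lifts of two arcs in $\Delta$, meeting once. Let $L$ be as in Lemma~\ref{bddgen}, so that $P=U_a\rtimes L$ is the stabilizer of the class $a$ in $\Gamma$.

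\subsection{The stabilizer of a triple disk}

\begin{proposition}\label{small}
The stabilizer $N_\Delta$ of a triple disk is small in $N$.
\end{proposition}

\begin{proof}
Let $H\leq G$ be the lift of the pure braid group of the complementary disk that is the identity over $\Delta$. By A'Campo's theorem and the proof of Lemma~\ref{triple}, it maps onto $L$ with kernel $N_\Delta$. This kernel is of type $\F_{k-1}$, and it fixes the curves $a$ and $b$.

Let $\mathcal T$ be the set of $x\in G$ with the following property: every $N_\Delta$-finite subcomplex $B\subset\E G$ lies in an $N$-finite subcomplex in which each sphere $\sigma$ of $B$ is homotopic to $x\sigma$. Since $G$ permutes the $N$-finite subcomplexes, $\mathcal T$ is a subgroup. By Corollary~\ref{relative}(2), applied with genus $g-1$ and $r=0$, it contains the point-pushing subgroups of both $a$ and $b$, together with $T_a^2$ and $T_b^2$. Its image in $\Gamma$ therefore contains $U_a$ and $U_b$. By Lemma~\ref{bddgen}, the subgroup $H_0=H\cap N\mathcal T$ has finite index in $H$.

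Apply Section~\ref{closed} to $N_\Delta\lhd H_0$. We obtain a skeleton $K_\Delta$, maps $\varphi_s$, and a bounded set $\A_0$ as in Proposition~\ref{generation}. Let $j:K_\Delta\to\E G$ be cellular and equivariant. Write each letter as $s=n_sx_s$, with $n_s\in N$ and $x_s\in\mathcal T$. There is a single $N$-finite subcomplex $A$ in which $j(\A_0)$ dies, and in which
\[j\varphi_s\sigma\simeq s\cdot j\sigma\simeq n_s\cdot j\sigma\]
for every letter $s$ and every sphere $\sigma$. The set of $\sigma$ for which $j\sigma$ dies in $A$ is thus closed, contains $\A_0$, and is invariant under each $\varphi_s$. It therefore contains every sphere, and $j$ extends to an equivariant map $\E N_\Delta^{(k)}\to A$.
\end{proof}

By Lemma~\ref{triple} and $(*)$, the stabilizer in $N$ of each simplex of $\X_v^{(k)}$ is of type $\F_{k-1}$. We have just seen that the vertex stabilizers are small in $N$.

\begin{corollary}\label{parabolic}
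The preimage $G_P$ of $P$ in $G$ is of type $\F_k$.
\end{corollary}

\begin{proof}
The stabilizer of $a$ in $\Sp_{2g}(\Z)$ is transitive on tuples, of a given length, of mutually orthogonal unimodular planes in $a^\perp$. So by Lemma~\ref{triple}, the group $G_P$ acts cocompactly on $\X_a^{(k)}$. The stabilizer of a simplex is an extension of an arithmetic group by its stabilizer in $N$, and so is of type $\F_{k-1}$.

The stabilizer of a vertex acts cocompactly on a $(k-1)$-connected complex on which its arithmetic quotient acts freely. By Proposition~\ref{small} and Lemma~\ref{borel}, it is small in $G_P$. Now Lemmas~\ref{disks} and~\ref{borel} show that $G_P$ is small in itself.
\end{proof}

\subsection{Tame elements}

We now apply Section~\ref{closed} to $N\lhd G$, with skeleton $K$. We include among the letters lifts of generators of $L$, and of Mal'cev bases of $U_a$ and $U_b$. For words $w$ and $w'$ with the same image in $\Gamma$, write $w\equiv w'$ modulo $\A$ if $\varphi_{w'}$ is homotopic in $K_\A$ to an $N$-translate of $\varphi_w$. By (F1), this always holds modulo some bounded set. If it holds modulo $\A$, then for all words $x,y$ and all closed sets $\B$,
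\begin{equation}\label{rules}
xwy\equiv xw'y\ \text{ modulo } x\A,\qquad\text{and}\qquad w\B\subset w'\B+\A.
\end{equation}

Call a set $\mathcal W$ of words \emph{tame} if $\sum_{w\in\mathcal W}w\A$ is bounded for every bounded $\A$. Finite unions and products of tame sets are tame. The rules (\ref{rules}) give the following \emph{rewriting principle}. Suppose that each word $w_i$ in some family can be turned into $w_i'$ by substitutions from a fixed finite list, each valid in $\Gamma$. Suppose also that the prefix preceding each substitution lies in a fixed tame set. Then all the congruences $w_i\equiv w_i'$ hold modulo a single bounded set. In particular, if $\{w_i'\}$ is tame, so is $\{w_i\}$.

Call $\gamma\in\Gamma$ \emph{tame} if each of $\gamma^{\pm1}$ is represented by a word $x$ such that $\{x^j:j\geq0\}$ is tame. Rewriting from left to right shows that the choice of $x$ is irrelevant. An element with a tame positive power is tame. A product of two commuting tame elements is also tame, since $(xy)^j$ can be rewritten as $x^jy^j$ using only prefixes of the form $x^iy^l$.

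\begin{proposition}\label{tame}
For every primitive $v$, the element $t_v^2$ is tame.
\end{proposition}

\begin{proof}
Let $x$ be a word representing $t_v^{\pm2}$, and let the bounded set $\A$ die in an $N$-finite $k$-complex $A\supset K$. By Lemma~\ref{disks}, there is an $N$-map $f:A\to\X_v^{(k)}$, and the maps $f\varphi_x$ and $x\cdot f$ are equivariantly homotopic on $K$. This map and homotopy lie in an $N$-cocompact subcomplex $\Y\subset\X_v^{(k)}$. Since $t_v$ fixes every plane orthogonal to $v$, Lemma~\ref{triple} shows that $x\Y=\Y$. Hence, for $\sigma\in\A$ and $j\geq0$, the sphere $f\varphi_x^j\sigma\simeq x^j\cdot f\sigma$ dies in $\Y$.

Consider the map $K\to\E N\times\Y$ given by the inclusion and $f$, made cellular. All the spheres $\varphi_x^j\sigma$ die in the $k$-skeleton of its target. By Lemma~\ref{borel}, that skeleton maps equivariantly to an $N$-finite subcomplex of $\E N$. The composite is homotopic to the inclusion of $K$ in a larger $N$-finite subcomplex, and every $\varphi_x^j\sigma$ dies there.
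\end{proof}

Let $U$ be $U_a$ or $U_b$. The square of any element of $U$ is a product of commuting powers of elements $t_v^2$, so every element of $U$ is tame. Let $u_1,\dots,u_d$ be the chosen Mal'cev basis, with $u_d$ generating the center. Represent $u\in U$ by its normal form $\nu(u)=u_1^{e_1}\cdots u_d^{e_d}$. The set of normal forms is tame.

\begin{lemma}\label{uniform}
There is a bounded set $\A_1$ modulo which
\[\nu(u)\,y\equiv\nu(uy)\qquad\text{and}\qquad\nu(u)\,s\equiv s\,\nu(s^{-1}us),\]
for both choices of $U$, all $u\in U$, all letters $y$ of $U$, and all letters $s$ of $L$.
\end{lemma}

\begin{proof}
For the first congruence, move $y$ to its place one letter at a time. Each interchange creates a bounded power of $u_d$, which we move at once to the right-hand end. Every prefix that occurs is a product of boundedly many powers of the $u_i$, so the rewriting principle applies.

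For the second, move $s$ to the left using the substitutions $ys\to s\,\nu(s^{-1}ys)$. The prefixes that occur are prefixes of $\nu(u)$. Then put the word following $s$ into normal form by repeated use of the first congruence.
\end{proof}

\subsection{Proofs of the main theorems}

We now use the fact that $L$ normalizes both $U_a$ and $U_b$, while being boundedly generated by them up to a finite set. This is the configuration exploited by Shalom \cite{Sha}.

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Corollary~\ref{parabolic}, Proposition~\ref{generation} applies to $N\lhd G_P$, with the letters of $L$ and $U_a$. Let $\A_0$ be the resulting bounded set. Put
\[\B_0=\A_1+\sum_{u\in U_a}\nu(u)\A_0,\qquad\B_r=\sum_{|z|\leq r}z\B_0,\]
where $z$ ranges over words in the letters of $L$. Each $\B_r$ is bounded. We show that these sets exhaust all spheres, and then that they stabilize.

Let $\B_\infty=\bigcup_r\B_r$. Every word $w$ in the letters of $L$ and $U_a$ is congruent modulo $\B_\infty$ to a word $z\nu(u)$. This follows by adding letters on the right and applying Lemma~\ref{uniform} after the prefix $z$. Hence $w\A_0\subset\B_\infty$ for every such $w$, and so $\B_\infty$ contains every sphere. Consequently every bounded set lies in some $\B_r$.

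By tameness, there is $c\geq0$ with $\nu(u)\B_0\subset\B_c$ for all $u\in U_a\cup U_b$. If $|z|\leq r$, then Lemma~\ref{uniform} gives $\nu(u)z\equiv z\,\nu(z^{-1}uz)$ modulo $\B_r$. Therefore
\[\nu(u)\B_r\subset\B_{r+c}\qquad\text{for all }r\geq0\text{ and all }u\in U_a\cup U_b.\]
By Lemma~\ref{bddgen}, there is thus a constant $M$ such that \emph{every} element of $L$ is represented by a word $z'$ satisfying $z'\B_r\subset\B_{r+M}$ for all $r$.

There are only finitely many words $z$ of length $M+1$ in the letters of $L$. Choose $z'$ as above for each, and choose $r_0$ so that $z\equiv z'$ modulo $\B_{r_0}$ for all of them. For $r\geq r_0$ we obtain
\[z\B_r\subset z'\B_r+\B_{r_0}\subset\B_{r+M},\]
and so $\B_{r+M+1}=\B_{r+M}$. The set of all spheres is therefore the bounded set $\B_{r_0+M}$, and $\SI_g$ is of type $\F_k$.

By Corollary~\ref{relative}(1) and induction on $r$, every $\SI_{g,r}$ with $g\geq g_k$ is of type $\F_k$. This completes the induction on $k$.
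\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The Burau representation at $t=-1$ is given by the homology of the branched double cover of the disk \cite[Section 2]{BMP}. For $n=2g+1$, its kernel is the kernel of the map from the pure braid group to $\Gamma_g$. This is an extension of $\SI_g$ by the cyclic group generated by the boundary twist. For $n=2g+2$, gluing together the two boundary circles of the cover identifies the pure braid group with $G_{g,1}$, and the representation with $H_1(S_{g+1})$. Hence $\BI_{2g+2}\cong\SI_{g,1}$. Both groups are of type $\F_k$ when $g\geq g_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
The fixed set of $\iota$ in Teichm\"uller space is contractible, and $\SI_g$ acts on it freely and properly. Each component of the hyperelliptic locus is homeomorphic to the quotient (see \cite{Hain,BMP}). It is therefore a $K(\SI_g,1)$, and Theorem~\ref{thmA} applies.
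\end{proof}

Two questions remain. The first is the exact range, where \cite{BCM} suggests the answer. The second is the free group analog. Proposition~\ref{small} uses point pushing along both $a$ and $b$, and we know a counterpart in $\Out(F_n)$ for only one of these.

\begin{problem}
Is $\SI_g$ of type $\F_{g-2}$ for every $g\geq3$? Is the group $\mathcal{ST}(n)$ of \cite{BF} of type $\F_k$ when $n$ is large compared with $k$?
\end{problem}

\end{document}
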